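\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sd}{\mathsf d}
\newcommand{\I}[1]{\big[\!\big[#1\big]\!\big]}

\title{Calabi flow through conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every K\"ahler cone metric on $\bC^n$, in every dimension, is the initial value of a unique smooth asymptotically conical expanding soliton of the Calabi flow. No smallness or curvature assumption is made on the cone. As an application, we show that the Calabi flow on a compact K\"ahler manifold instantly smooths any metric with isolated conical singularities. In particular, the flow continues smoothly and uniquely through every finite time singularity of this type.
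\end{abstract}

\maketitle

\section{Introduction}

Calabi's program asks for a canonical metric in each K\"ahler class, the basic case being that of constant scalar curvature (cscK). Let $(M,\omega_M)$ be a compact K\"ahler manifold of dimension $n$, and write $dd^c=\sqrt{-1}\partial\bar\partial$ and $\omega_\varphi=\omega_M+dd^c\varphi$. Calabi \cite{Ca} proposed to look for such metrics with the flow
\begin{equation}\label{CF}
\partial_t\varphi=R(\omega_\varphi)-\underline R,
\end{equation}
where $R=\tr_\omega\Ric(\omega)$ and $\underline R$ is its average. Chen--Zheng \cite{CZ} introduced a second order substitute, the pseudo Calabi flow. Cheng--Tian \cite{CT} adapted the estimates of Chen--Cheng \cite{CC} to show that it smooths initial data whose volume form is $C^0$ close to a smooth one. Chen, Cheng and Xu have since proved that it exists for all time (see \cite[Theorem 6.5]{Mod}).

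The behaviour of \eqref{CF} itself has turned out to be different.

\begin{thm}\label{known}
\begin{enumerate}
\item (Chen--Li--Wang--Zheng \cite{CLWZ}) If $n=2$, the Calabi flow exists for all time from any smooth initial metric.
\item (OpenAI \cite{OA}) There is a Calabi flow on $\mathbb{CP}^{10}$ that becomes singular in finite time.
\item (Streets \cite{St}, Berman--Darvas--Lu \cite[Section 6]{BDL}) There is a continuous semigroup of contractions on the Mabuchi completion $(\mathcal E^2,d_2)$ of the space of K\"ahler potentials, the weak Calabi flow, which agrees with the smooth flow while the latter exists.
\end{enumerate}
\end{thm}

Singularities in dimension $7$ have been reported by Kitamura (see \cite[Section 1.1]{CLWZ}). In high dimensions, Calabi's approach therefore depends on a new question: does the flow become smooth again after a singularity? The singularity in \cite{OA} is modelled on a shrinking soliton that ends in a K\"ahler cone, so the first case to understand is that of conical points. The smoothing theory of Chen--He \cite{CH} and He--Zeng \cite{HZ} does not apply to them. It needs the initial metric to be $L^\infty$ close to a smooth one, whereas the eigenvalues of a cone metric may tend to $0$ or to $\infty$ at the vertex.

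In this paper we answer the question for all isolated conical points, in all dimensions. Given weights $a_1,\dots,a_n>0$, put
\[
\delta_L(z)=(L^{a_1/2}z_1,\dots,L^{a_n/2}z_n),\qquad \xi=\operatorname{Re}\sum a_jz_j\partial_{z_j},\qquad f^L=L^{-1}f\circ\delta_L .
\]
We call a function \emph{invariant} if it is invariant under the Reeb flow $z_j\mapsto e^{\sqrt{-1}a_js}z_j$.

\begin{defn}
A \emph{cone potential} is a smooth, positive, invariant, strictly plurisubharmonic (psh) function $\rho$ on $\bC^n\setminus\{0\}$ with $\xi\rho=\rho$. We set $\rho(0)=0$. A function $\psi$ is \emph{asymptotic to $\rho$} at infinity (or at $0$) if
\[
|\nabla^k(\psi-\rho)|=o(\rho^{1-k/2})\quad\text{for all }k\ge0
\]
as $\rho\to\infty$ (or $\rho\to0$). Norms and derivatives are those of $dd^c\rho$.
\end{defn}

The metrics $dd^c\rho$ are K\"ahler cones in the usual Sasakian sense. For $n\ge2$ they form an infinite dimensional family. A smooth strictly psh function $\Phi$ on $\bC^n$ is an \emph{expander} if
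\begin{equation}\label{EX}
2R(dd^c\Phi)=\Phi-\xi\Phi .
\end{equation}
Equivalently, $\Phi_t:=\Phi^{1/\sqrt t}$ solves $\partial_t\Phi_t=R(dd^c\Phi_t)$ for $t>0$. If $\Phi$ is asymptotic to $\rho$ at infinity, then $\Phi_t\to\rho$ as $t\to0$. Our first result is the following.

\begin{thm}\label{main1}
For every $n$ and every cone potential $\rho$ on $\bC^n$, there is exactly one expander $\Phi$ asymptotic to $\rho$ at infinity. It is invariant, and $|\nabla^k(\Phi-\rho)|=O(\rho^{-1-k/2})$ at infinity for all $k$.
\end{thm}

We say that $\varphi_0\in C^0(M)$ has \emph{isolated conical singularities} if two conditions hold. First, $\omega_{\varphi_0}$ is a smooth K\"ahler metric outside a finite set $\Sigma$. Second, near each $p\in\Sigma$, in some holomorphic coordinates centred at $p$, some local potential $h+\varphi_0$ (with $dd^ch=\omega_M$) is asymptotic at $0$ to a cone potential $\rho_p$.

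\begin{thm}\label{main2}
Let $\varphi_0$ have isolated conical singularities. Then there are $t_0>0$ and a smooth Calabi flow $\varphi(t)$ on $M\times(0,t_0]$ such that:
\begin{enumerate}
\item $\|\varphi(t)-\varphi_0\|_{C^0}\le C\sqrt t$ and $|Rm(\omega_{\varphi(t)})|\le C/\sqrt t$;
\item $\varphi$ is smooth on $(M\setminus\Sigma)\times[0,t_0]$;
\item at each $p\in\Sigma$, the rescaled potentials $(h+\varphi(t))^{1/\sqrt t}$ converge in $C^\infty_{loc}(\bC^n)$, as $t\to0$, to the expander of $\rho_p$;
\item $\varphi(t)$ is the weak Calabi flow from $\varphi_0$. In particular it is the only smooth flow that tends to $\varphi_0$ uniformly, or in $d_2$.
\end{enumerate}
\end{thm}

\begin{cor}\label{through}
Suppose that a smooth Calabi flow on $M\times[0,t_*)$ converges in $C^\infty_{loc}(M\setminus\Sigma)$, as $t\to t_*$, to a potential with isolated conical singularities at $\Sigma$. Then for some $t_0>0$ its weak continuation is a smooth Calabi flow on $(M\times[0,t_*+t_0])\setminus(\Sigma\times\{t_*\})$.
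\end{cor}

For example, the shrinking soliton of \cite[Section 3]{OA} has momentum profile $xG(x/\sqrt{-t})$, where $G$ tends to a constant $c>0$ at infinity. As $t\uparrow0$ it converges away from the origin to a multiple of the cone $dd^c|z|^{2c}$. Theorem \ref{main1} extends it to a Calabi flow on $\bC^{10}\times\mathbb R$ with exactly one singular point. Conicality of the limit is a hypothesis in Corollary \ref{through}. We do not show that all singularities are conical, and we do not decide whether singularities occur for $3\le n\le6$.

The closest earlier results concern the Ricci flow. Conlon--Deruelle \cite{CD} constructed K\"ahler--Ricci expanders out of cones. Gianniotis--Schulze \cite{GS} and Chen--Hallgren--Lavoyer \cite{CHL} used expanders to start the flow from conical points, and we follow the same two-step plan. The difficulty here is that \eqref{EX} is of fourth order and has no maximum principle. Our estimates borrow three ideas: a weighted volume computation made on surfaces in \cite[Lemma 3.2.1]{CLWZ}, the weighted comparison principle of Berman--Witt Nystr\"om \cite{BW}, and the auxiliary equation and second order estimates of \cite{CC}. The main new steps are the $C^0$ estimate (Theorem \ref{C0}) and the uniform decay at infinity (Proposition \ref{decay}).

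The paper is organized as follows. Section 2 contains preliminaries. Sections 3 and 4 prove a priori estimates for expanders, in the order
\begin{gather*}
\text{weighted volume}\ \Longrightarrow\ \text{potential}\ \Longrightarrow\ \text{volume form}\\
\Longrightarrow\ \text{local smooth bounds}\ \Longrightarrow\ \text{decay at infinity}.
\end{gather*}
Section 5 constructs the expander by deforming the flat cone. Section 6 proves Theorem \ref{main2} and the uniqueness of the expander.

\section{Preliminaries and background}

For a K\"ahler metric $\omega$ we write $\mu=\omega^n$, $\Delta f=g^{i\bar j}f_{i\bar j}$ and $\langle\nabla f,\nabla h\rangle=\operatorname{Re}g^{i\bar j}f_ih_{\bar j}$. We regard $\nabla f$ as the vector field $h\mapsto\langle\nabla f,\nabla h\rangle$, so that $\dv\nabla f=\Delta f$. The $(2,0)$ part of the Hessian is $Df$. The linearization of $-R$ is
\begin{equation}\label{lich}
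\Delta^2v+\langle\Ric,dd^cv\rangle=\operatorname{Re}D^*Dv-\langle\nabla R,\nabla v\rangle .
\end{equation}
We write $R(\Psi)=R(dd^c\Psi)$ and $|a|=\sum a_j$, and $|U|$ is the Lebesgue measure of $U$. By homogeneity, $\det\rho_{j\bar k}$ is comparable to $\rho^{n-|a|}$, and $|\{\rho<r\}|=cr^{|a|}$. Also $\sqrt{-1}\partial\rho\wedge\bar\partial\rho\le\rho\,dd^c\rho$.

\subsection*{The moment map}
Let $\Psi$ be smooth, invariant and strictly psh on $\bC^n$, and put $x=\xi\Psi$. Then $\nabla x=\xi$ and $\Delta x=\dv\xi$. The function $s\mapsto\Psi(\delta_{e^s}z)$ is convex, and bounded as $s\to-\infty$, so $x\ge0$. Along an invariant path $\Psi+sv$ we have, for any smooth function $k$,
\begin{equation}\label{DH}
\frac{d}{ds}\big(k(x)\mu\big)=\big(k'(x)\xi v+k(x)\Delta v\big)\mu=\dv\big(k(x)\nabla v\big)\mu .
\end{equation}

We also use the following results of Caffarelli--Kohn--Nirenberg--Spruck \cite{CKNS} and Ko\l odziej \cite{Ko}. If $f>0$ is smooth on a closed ball and $q>1$, there is a smooth psh function $v$ on the ball with
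\begin{equation}\label{Kol}
\det v_{j\bar k}=f,\qquad -C\|f\|_{L^q}^{1/n}\le v\le0 .
\end{equation}

\begin{lem}\label{comp}
Let $\psi$ be smooth and strictly psh on a bounded open set $\Omega$, and assume that $U=\{\Psi<\psi\}\Subset\Omega$.
\begin{enumerate}
\item If $\|\det\Psi_{j\bar k}\|_{L^q(\Omega)}\le C_0$ with $q>1$, then $\psi-\Psi\le C|U|^\gamma$. Here $\gamma=\gamma(n,q)>0$, and $C$ depends only on $n,q,C_0$ and the diameter of $\Omega$.
\item If $\Omega$ and $\psi$ are invariant and $k\ge0$, then
\[
\int_Uk(\xi\psi)(dd^c\psi)^n\le\int_Uk(\xi\Psi)(dd^c\Psi)^n .
\]
\end{enumerate}
\end{lem}

\begin{proof}
For (1), fix $1<q'<q$. By H\"older's inequality we can choose $f$ with $f\ge\det\Psi_{j\bar k}$ on $\{\Psi\le\psi-\eps\}$ and $\|f\|_{L^{q'}}\le C|U|^{1/q'-1/q}$. The comparison principle gives $\psi-\eps+v\le\Psi$, with $v$ from \eqref{Kol}. For (2), note that by \eqref{DH} the right side is unchanged when $\Psi$ is replaced by a regularized maximum of $\Psi$ and $\psi-\eps$. In both cases let $\eps\to0$.
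\end{proof}

\subsection*{The reference potential}
Let $\hat\rho$ be a regularized maximum of $\rho$ and $\frac12+\eps|z|^2$ on $\{\rho\le1\}$, extended by $\rho$ outside. It is smooth, invariant and strictly psh. Equation \eqref{EX} has a formal solution $\rho+\sum_{k\ge1}\rho_k$ with $\xi\rho_k=(1-2k)\rho_k$. Indeed $(1-\xi)\rho_k=2k\rho_k$, so each $\rho_k$ is determined by the preceding terms.

Let $\chi$ be a cutoff with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. If the numbers $r_k$ are large and increase fast enough, then
\[
\Phi_*=\hat\rho+\sum_{k\ge1}\chi(\rho/r_k)\rho_k
\]
is strictly psh, and the error
\[
E=R(\Phi_*)-P_0,\qquad P_0:=\tfrac12(\Phi_*-\xi\Phi_*),
\]
\emph{decays rapidly}: all its derivatives are $O(\rho^{-m})$ for every $m$.

The subscript $0$ will refer to $\omega_0=dd^c\Phi_*$; for instance $x_0=\xi\Phi_*$. Put $\sigma=\Phi_*+C\ge e$, which is comparable to $1+\rho$. The metric $\omega_0$ has bounded geometry, the covariant derivatives of $\xi$ of order at least one are bounded, and
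\[
|Rm_0|_0\le C\sigma^{-1},\qquad|\nabla\sigma|_0^2+|\xi|_0^2\le C\sigma,\qquad|dd^cP_0|_0\le C\sigma^{-2}.
\]
Moreover $\xi\sigma\ge0$, and $\dv_0\xi\to n$ at infinity.

\begin{lem}\label{qual}
If $\Phi$ is an expander asymptotic to $\rho$, then $u=\Phi-\Phi_*$ decays rapidly.
\end{lem}

\begin{proof}
Write $f=O_\infty(\rho^b)$ if $|\nabla^kf|=O(\rho^{b-k/2})$ for all $k$. We have
\begin{equation}\label{ueq}
-\rho\,\xi(u/\rho)=u-\xi u=2\big(R(\Phi)-R(\Phi_*)+E\big).
\end{equation}
If the right side is $O_\infty(\rho^b)$ with $b<1$, integration along $\xi$ from infinity gives $u=O_\infty(\rho^b)$. The right side is then $O_\infty(\rho^{b-2})$. We may start with $b=-1$.
\end{proof}

In Sections 3 and 4, $\Phi$ is an invariant expander asymptotic to $\rho$, and
\[
\omega=dd^c\Phi,\qquad x=\xi\Phi,\qquad u=\Phi-\Phi_*,\qquad F=\log\frac{\mu}{\mu_0}.
\]
Lemma \ref{qual} shows that the integrals below converge and that the integrations by parts are valid. It gives no uniform bounds. Unless they carry the subscript $\Phi$, constants do not depend on $\Phi$. They are uniform when the weights and $\rho|_{S^{2n-1}}$ vary in a compact subset of $(0,\infty)^n\times C^\infty(S^{2n-1})$ consisting of cone potentials. In such a family we use the same $r_k$, so that $\Phi_*$ varies continuously in $C^\infty_{loc}$.

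\section{$C^0$ estimates for expanders}

The goal of this section is the following theorem.

\begin{thm}\label{C0}
There are $\kappa\in(0,1)$ and $C$ such that
\[
|u|\le C\sigma^{1-\kappa},\qquad C^{-1}\sigma\le1+x\le C\sigma,\qquad|R|\le C\sigma,\qquad|F|\le C\log\sigma .
\]
\end{thm}

We start with the weighted volume along the flow $\Phi_t$. Fix $0<\alpha\le\frac1{2n+1}$ with $n+\alpha(n-|a|)>0$.

\begin{lem}\label{vol}
Let $\Gamma=\log\det(\Phi_t)_{j\bar k}-\Phi_t$, $V=e^{\alpha\Gamma}$ and $\mu_t=(dd^c\Phi_t)^n$. Then
\[
\sup_{0<t\le1}\int V\mu_t+\int_0^1\!\!\int VR(\Phi_t)^2\mu_t\,dt\le C .
\]
\end{lem}

\begin{proof}
Work with the metric $dd^c\Phi_t$, in a unitary frame. Put
\[
X=\Delta\Gamma=-R-n,\quad Y=|\nabla\Gamma|^2,\quad P=\Gamma_{i\bar j}\Gamma_{\bar i}\Gamma_j,\quad N_{ij}=\Gamma_{ij}+\alpha\Gamma_i\Gamma_j,
\]
and
\[
J=-\int V\langle\nabla X,\nabla\Gamma\rangle=\int V(X^2+\alpha XY).
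\]
We have $\Ric_{i\bar j}=-\Gamma_{i\bar j}-\delta_{ij}$ and $\Gamma_{ij\bar i}=X_j+\Ric_{j\bar k}\Gamma_k$. Integrating the divergences of $V\Gamma_{i\bar j}\Gamma_j$ and $VN_{ij}\Gamma_{\bar j}$ gives
\[
J=\int V(|dd^c\Gamma|^2+\alpha P),\qquad(1-\alpha)\int VP=\int V(|N|^2-X^2-Y).
\]
Now $|dd^c\Gamma|^2\ge X^2/n$, $\frac\alpha{1-\alpha}\le\frac1{2n}$ and $\alpha\int VY=-\int VX$. Hence
\[
J\ge\int V\Big(\frac{X^2}{2n}+\frac X{1-\alpha}\Big).
\]
Since $\partial_t\Gamma=\Delta R-R$ and $\partial_t\mu_t=\Delta R\,\mu_t$, we obtain
\[
\frac d{dt}\int V\mu_t=-\alpha(1+\alpha)J-\alpha\int VR\mu_t\le-c\int VR^2\mu_t+C\int V\mu_t .
\]
Finally, $\det(\Phi_t)_{j\bar k}\le C_\Phi(\rho+\sqrt t)^{n-|a|}$ and $\Phi_t\ge\rho-C_\Phi$. By the choice of $\alpha$ and dominated convergence, $\int V\mu_t$ tends, as $t\to0$, to the corresponding integral for $\rho$. This limit is finite and independent of $\Phi$. Gronwall's lemma finishes the proof.
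\end{proof}

Let $L_*\ge2$ be the least number for which $|\Phi-\rho|\le\frac14(\rho+L_*)$ on $\bC^n$. We have no bound for it yet. For $L\ge L_*$,
\begin{equation}\label{rough}
|\Phi^L-\rho|\le\tfrac14(\rho+1),\qquad\tfrac14\rho-\tfrac12\le\xi\Phi^L\le3\rho+1 .
\end{equation}
The second pair of inequalities follows from the first by convexity along $\xi$, comparing the values at $\delta_{1/e}z$, $z$ and $\delta_ez$. Put $G_L=\log\det\Phi^L_{j\bar k}$. We claim that for $L\ge L_*$,
\begin{equation}\label{two}
\|e^{G_L}\|_{L^{1+\alpha}(\{\rho\le4\})}\le C,\qquad\int_{\{\rho\le4\}}|\Phi^L-\xi\Phi^L|\,(dd^c\Phi^L)^n\le\frac CL .
\end{equation}
The first bound is Lemma \ref{vol} at $t=L^{-2}$. For the second, choose $L'\in[L,2L]$ such that $\int VR^2\mu_t\le CL^2$ at $t=L'^{-2}$. Since $2R(\Phi^{L'})=L'^2(\Phi^{L'}-\xi\Phi^{L'})$, the Cauchy--Schwarz inequality and the first bound give the claim for $L'$. Rescaling gives it for $L$.

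The second bound in \eqref{two} says that $\Phi^L$ is almost homogeneous, but only where its own volume form is not small. The next two lemmas turn this into a pointwise statement.

\begin{lem}\label{lower}
There is $\kappa>0$ such that $\Phi-\rho\ge-C(\rho+L_*)^{1-\kappa}$.
\end{lem}

\begin{proof}
Let $0<\kappa<\frac12$ and $A=\sup\,(\rho-\Phi)(\rho+L_*)^{\kappa-1}$. We may assume $A>0$, so that the supremum is attained at a point $z_0$. Put
\[
L=\rho(z_0)+L_*,\qquad l=L_*/L,\qquad r_0=1-l,\qquad b=AL^{-\kappa}\le\tfrac14 .
\]
Then $\Phi^L\ge f(\rho)$, where $f(r)=r-b(r+l)^{1-\kappa}$, with equality at a point of $\{\rho=r_0\}$. Moreover
\[
r_0f'(r_0)-f(r_0)=b\big(1-(1-\kappa)r_0\big)\ge\kappa b .
\]
On $\Omega=\{|\rho-r_0|<\frac12\}$ consider
\[
\psi=h(\rho):=f(\rho)-\tfrac1{20}(\rho-r_0)^2+\eps,\qquad\eps=c_\kappa b^2 .
\]
There $h'\ge\frac12$ and $h'+\rho h''\ge\frac14$, so $dd^c\psi\ge\frac14dd^c\rho$. The set $U=\{\Phi^L<\psi\}$ lies in $\{|\rho-r_0|^2\le20\eps\}$. If $c_\kappa$ is small, it follows that $U\Subset\Omega$ and that on $U$
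\[
\Phi^L\le f(r_0)+\tfrac14\kappa b,\qquad\xi\psi\ge f(r_0)+\tfrac34\kappa b .
\]
We apply Lemma \ref{comp}. (If $0\in\Omega$, replace $\rho$ by $\hat\rho^\Lambda$ in the definition of $\psi$ and let $\Lambda\to\infty$.) Part (1) and \eqref{two} give $\eps\le C|U|^\gamma$. At least half of $U$ lies in $\{\rho\ge c|U|^{1/|a|}\}$. Hence $\int_U(dd^c\rho)^n\ge c'_\kappa b^N$, with $N$ independent of $\kappa$.

In part (2), take $0\le k\le1$ with $k=0$ below $f(r_0)+\frac12\kappa b$ and $k=1$ above $f(r_0)+\frac34\kappa b$. We get
\[
\int_{U\cap\{\xi\Phi^L-\Phi^L\ge\kappa b/4\}}(dd^c\Phi^L)^n\ge\int_U(dd^c\psi)^n\ge4^{-n}c_\kappa'b^N .
\]
By \eqref{two}, $b^{N+1}\le C_\kappa/L$. If $\kappa\le1/(N+1)$, this bounds $A=bL^\kappa$.
\end{proof}

\begin{lem}\label{upper}
There is $\kappa'>0$ such that $\Phi-\rho\le C(\rho+L_*)^{1-\kappa'}$.
\end{lem}

\begin{proof}
Fix $L\ge L_*$ and let $w=\Phi^L-\rho$. It suffices to show $w\le CL^{-\kappa'}$ on $\{\rho\le1\}$, and by \eqref{rough} we may assume that $L$ is large. For $0\le s\le1$ put $\Psi_s=\rho+sw$, $y_s=\xi\Psi_s$ and $\nu_s=(dd^c\Psi_s)^n$. For $0<r\le1$ let $k(y)=y^{-n-1}\chi(y/r)$, where we choose $\chi'>0$ on $(1,2)$. Note that $k(y_s)$ vanishes near the origin. By \eqref{DH} and two integrations by parts in the metric $dd^c\Psi_s$,
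\begin{align*}
\frac d{ds}\int(\Psi_s-y_s)k(y_s)\nu_s&=\int k(y_s)\big(w-\langle\nabla\Psi_s,\nabla w\rangle\big)\nu_s\\
&=\int w\big((n+1)k(y_s)+y_sk'(y_s)\big)\nu_s .
\end{align*}
The last factor is nonnegative by the choice of $k$. Since $\Psi_0=y_0$, we find
\begin{equation}\label{energy}
\int_0^1\!\!\int w\,\frac{\chi'(y_s/r)}{r\,y_s^n}\,\nu_s\,ds=\int(\Phi^L-\xi\Phi^L)k(y_1)\nu_1\le Cr^{-n-1}L^{-1}.
\end{equation}
For the inequality, use $k(y_1)\le Cr^{-n-1}(1+\rho)^{-n-1}$ and sum \eqref{two} over the scales $2^jL$.

By \eqref{rough}, the weight on the left of \eqref{energy} is supported in $\{\rho\le10\}$. On this set $w\ge-CL^{-\kappa}$ by Lemma \ref{lower}, and $\nu_s$ has bounded mass by the Chern--Levine--Nirenberg inequality. If $s\le cr$ and $1.2r\le\rho\le1.8r$, the weight is at least $c$ and $\nu_s\ge2^{-n}(dd^c\rho)^n$. Therefore
\[
\int_{\{1.2r\le\rho\le1.8r\}}w_+\,(dd^c\rho)^n\le Cr^{-n-2}L^{-\kappa}.
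\]
Apply the mean value inequality to $\Phi^L$ on Euclidean balls of radius $d\le cr^N$, with $N$ large depending on the weights. This gives
\[
w\le Cr^{-N}\big(d+d^{-2n}L^{-\kappa}\big)\quad\text{on }\{\rho=1.5r\}.
\]
Take $d=L^{-\kappa/(2n+1)}$ and $\kappa'$ small. Then $w\le CL^{-\kappa'}$ on $\{\rho=1.5r\}$ for all $r\in[L^{-\kappa'},1]$. On the remaining set $\{\rho\le1.5L^{-\kappa'}\}$ we have $w\le\Phi^L\le CL^{-\kappa'}$, since $\xi\Phi^L\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C0}]
After decreasing $\kappa$, the two lemmas give $|\Phi-\rho|\le C(\rho+L_*)^{1-\kappa}$. If $L_*$ were large, this would be at most $\frac14(\rho+L_*/2)$, contradicting minimality. So $L_*\le C$. The bounds for $u$, $x$ and $R$ follow, using \eqref{rough} and \eqref{EX}.

For $F$, it suffices to show that $m_\pm(L):=\sup_{\{\rho\le1\}}(\pm G_L)$ is at most $C\log L$ for $L\ge L_*$. We work on $\Omega=\{\rho\le4\}$ with the metric $dd^c\Phi^L$, so that $|\Delta G_L|=|R(\Phi^L)|\le C_1L^2$. We have $\Phi^L\le\frac32$ on $\{\rho\le1\}$ and $\Phi^L\ge\frac{11}4$ on $\partial\Omega$. Let $A\ge1$ and $K=2C_1L^2+A$.

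By \eqref{two}, the $L^{1+\alpha/2}$ norm of $e^{G_L}$ on $Z=\{G_L\ge s\}\cap\Omega$ is at most $Ce^{-cs}$. For $s=C\log K$, \eqref{Kol} therefore gives a smooth psh function $-1\le v\le0$ with $\det v_{j\bar k}\ge K^ne^{G_L}$ on $Z$. On $Z$ we have $\Delta v\ge nK$, and hence $\Delta(G_L+v-A\Phi^L)>0$. So $G_L+v-A\Phi^L$ attains its maximum outside $Z$ or on $\partial\Omega$.

Next, at an interior maximum of $-G_L-A(\Phi^L-\hat\rho/8)$ we have $\Delta\hat\rho\le CL^2$, and hence $-G_L\le C\log L$. In both cases we conclude that
\[
m_\pm(L)\le\max\big\{C\log L+C_A,\ m_\pm(4L)+C-A/2\big\},
\]
with $C$ independent of $A$. Since $F$ is bounded by some $C_\Phi$, we also have $m_\pm(4^jL)\le C_{\Phi,L}+Cj$. Fix $A$ large compared with these constants $C$ and iterate. The term containing $m_\pm(4^jL)$ tends to $-\infty$, and we get $m_\pm(L)\le C\log L+C_A$.
\end{proof}

\section{Higher order estimates}

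In this section we make Lemma \ref{qual} uniform.

\begin{thm}\label{high}
We have $C^{-1}\omega_0\le\omega\le C\omega_0$, and $|\nabla_0^ku|_0\le C_{k,m}\sigma^{-m}$ for all $k$ and $m$.
\end{thm}

Throughout, $S=\tr_{\omega_0}\omega$ and $T=\tr_\omega\omega_0$. Thus $S\le e^FT^{n-1}$, $T\le e^{-F}S^{n-1}$ and $\Delta u=n-T$.

\subsection{Local estimates}
The two lemmas of this subsection are adaptations of arguments in \cite{CC}.

\begin{lem}[Estimate of $S$]\label{Lp}
Let $\theta$ be smooth, with $-\omega_0\le2dd^c\theta\le\omega_0$. Assume that $\theta$ grows at least linearly in the $\omega_0$-distance and that its gradient has polynomial growth. For every $p\ge1$ there are $\Lambda,N,C$, independent of $\theta$, such that
\[
\int S^pe^{-N|F|-p\Lambda(u+\theta)}\mu_0\le C\int(1+|R|)^Ne^{N|F|-p\Lambda(u+\theta)}\mu_0 .
\]
\end{lem}

\begin{proof}
Let $y=pF+\Lambda(u+\theta)$ and $w=\log S-F-y$. The Aubin--Yau inequality reads $\Delta\log S\ge\Delta_0F/S-CT$. We also have
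\[
\Delta F\le|R|+CT,\qquad\Delta(u+\theta)\le n-T/2,\qquad\Delta_0(u+\theta)\le S .
\]
Hence, for $\Lambda$ large,
\[
\Delta w\ge\frac{\Delta_0y}{pS}+T-C(1+|R|).
\]
Since $e^{pw}S^{-1}\mu=e^{(p-1)w-y}\mu_0$ and $|\nabla w|_0^2\le S|\nabla w|^2$,
\begin{align*}
\int e^{pw}\frac{\Delta_0y}{pS}\mu&=\frac1p\int e^{(p-1)w-y}\big(|\nabla y|_0^2-(p-1)\langle\nabla w,\nabla y\rangle_0\big)\mu_0\\
&\ge-\frac p4\int e^{pw}|\nabla w|^2\mu .
\end{align*}
The identity $\int e^{pw}(\Delta w+p|\nabla w|^2)\mu=0$ now gives
\[
\int e^{pw}T\mu\le C\int e^{pw}(1+|R|)\mu .
\]
The part of the right side where $T>2C(1+|R|)$ is absorbed on the left. On the rest, $S\le Ce^F(1+|R|)^{n-1}$. Finally use $T\ge ne^{-F/n}$ on the left.
\end{proof}

\begin{lem}\label{local}
Let $\Psi$ be smooth and strictly psh on the unit ball, with metric $g$. Assume that $|\Psi|$ and $|R(\Psi)|$ are bounded. Assume also that $g$, $g^{-1}$ and the Euclidean gradient of $R(\Psi)$ are bounded in $L^p$ for every $p<\infty$. Then on a smaller ball, $g^{-1}$ is bounded and $\Psi$ is bounded in $C^{2,\beta}$ for some $\beta>0$, in terms of these bounds.
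\end{lem}

\begin{proof}
Let $G=\log\det g$. The operator $e^G\Delta$ has divergence form, and its coefficient matrix and the inverse matrix are bounded in every $L^p$. By Moser iteration for such operators (see \cite{Tr}), a function $v\ge0$ with $\Delta v\ge-bv$, where $b$ is bounded in every $L^p$, is locally bounded in terms of its $L^1$ norm.

Since $\Delta G=-R$, this applies to $\cosh G$, so $G$ is locally bounded. Testing $\Delta G=-R$ against $G$ times a cutoff then bounds $|\nabla G|^2$ in $L^1_{loc}$. Bochner's formula and $\Ric=-dd^cG$ give
\begin{multline*}
e^{-G/2}\Delta\big(e^{G/2}|\nabla G|^2\big)=\big|DG+\tfrac12\partial G\otimes\partial G\big|^2+|dd^cG|^2\\
-2\langle\nabla R,\nabla G\rangle-\tfrac12R|\nabla G|^2 .
\end{multline*}
With $S_e=\sum\Psi_{j\bar j}$ we also have $\Delta S_e\ge\sum G_{j\bar j}\ge-S_e|dd^cG|$. Thus $v=e^{G/2}|\nabla G|^2+S_e+1$ satisfies $\Delta v\ge-C(1+S_e+|\nabla R|)v$, and so it is locally bounded. Now $g$ is uniformly Euclidean and $G$ is Lipschitz. The $C^{2,\beta}$ estimate for solutions with bounded Laplacian and positive H\"older continuous density \cite{Wa} applies.
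\end{proof}

After Lemma \ref{local}, Schauder estimates for $\Delta G=-R$ and $\det\Psi_{j\bar k}=e^G$ show that a $C^{k,\beta}$ bound for $R$ gives an interior $C^{k+4,\beta}$ bound for $\Psi$.

\begin{cor}\label{cpt}
On each compact set, $T$ and all derivatives of $\Phi$ are uniformly bounded.
\end{cor}

\begin{proof}
Take $\theta=\sigma/2$ in Lemma \ref{Lp}. By Theorem \ref{C0}, $S$ and $T$ are bounded in every $L^p_{loc}$. So $\Phi$ is bounded in $W^{2,p}_{loc}$, and $R=\frac12(\Phi-\xi\Phi)$ is bounded in $W^{1,p}_{loc}$. Apply Lemma \ref{local} and bootstrap with \eqref{EX}.
\end{proof}

\subsection{Decay at infinity}
Theorem \ref{C0} still allows the metric to be very irregular far from the origin. We rule this out with a weighted entropy estimate. Put
\[
B=F-1+e^{-F}\ge0,\qquad\sd=\sigma^{-1}|g^{-1}-g_0^{-1}|_0 .
\]

\begin{prop}\label{decay}
For every $m\ge2$,
\[
\int\sigma^m(B+\sd^2)\mu+\int\sigma^{m-2}u^2\mu_0\le C_m .
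\]
\end{prop}

\begin{proof}
Write $\I f=\int f\sigma^m\mu$, and let $\lesssim$ denote inequality up to a uniform constant depending on $m$. By Corollary \ref{cpt}, any fixed compact set contributes $O(1)$ to each integral. Put
\[
Q=R-P_0=\tfrac12(u-\xi u),\qquad H=dd^cF,\qquad\tau=T/\sigma,\qquad\ell=\log\sigma .
\]
Then $|Q|\lesssim\sigma$, $|\nabla\log\sigma|^2\lesssim\tau$ and $\Delta\sigma=T$. We have $|F|\lesssim\ell$ everywhere, and $|F|\lesssim\sigma\sd$ where $\sigma\sd\le\frac12$. It follows that
\begin{equation}\label{Fd}
|F|(\tau+\sigma^{-1})\lesssim\ell\sd .
\end{equation}
The plan is to bound $\mathcal I:=\I{B+Q^2+|H|^2}$ by $\I{\ell^4\sd^2}$, and then to recover $\sd^2$ with the gain of a power of $\sigma$.

\smallskip
\emph{Step 1: the entropy identity.} We have $\Delta F=-R+\tr_\omega\Ric_0$. Also $\xi F=\Delta x-\Delta_0x_0$, where $x=\Phi-2R$ and $x_0=\Phi_*-2P_0$. Therefore
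\[
\Delta F=-Q+O(\sd+|E|),\qquad\xi F=-2\Delta Q+O(\sd/\sigma).
\]
Multiply the second equation by $\sigma^mF\mu$, note that $F\,\xi F\,\mu=\xi(e^FB)\mu_0$, and integrate by parts:
\[
\I{(m\sigma^{-1}\xi\sigma+\dv_0\xi)B}=2\int Q\,\Delta(\sigma^mF)\mu+O\big(\I{\ell\sd^2}\big).
\]
The coefficient of $B$ is at least $\frac12$ outside a compact set, and
\[
\sigma^{-m}\Delta(\sigma^mF)=-Q+O\big(\ell\sd+\tau^{1/2}|\nabla F|+|E|\big).
\]
Moreover $|H|^2-(\Delta F)^2$ is the divergence of a vector field of size $O(|H||\nabla F|)$. Hence $\I{|H|^2}\lesssim\I{(\Delta F)^2+\tau|\nabla F|^2}$. Altogether,
\begin{equation}\label{s1}
\mathcal I\lesssim\I{\ell^2\sd^2+\tau|\nabla F|^2}+1 .
\end{equation}

\smallskip
\emph{Step 2: the gradient term.} Since $\Ric=\Ric_0-H$, the Chern--Lu inequality gives
\[
\Delta\log T\ge-|H|-C\tau .
\]
Let $Z=(\sqrt T-\sqrt{4n})_+$. It has compact support, and $\tau\lesssim\sd$ where $Z>0$. Let $W>0$ be a weight with $|\nabla\log W|^2\lesssim\tau$. Multiplying by $W(T-4n)_+$ and integrating, we get
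\[
4\int W|\nabla Z|^2\mu\le\int_{\{Z>0\}}W\big(T(|H|+C\tau)+C\sqrt{\tau T}\,|\nabla Z|\big)\mu ,
\]
and hence
\begin{equation}\label{Z}
\int W|\nabla Z|^2\mu\lesssim\int W\sigma\,\sd(|H|+\sd)\mu .
\end{equation}
Next, $T\lesssim1+Z^2\le1+T$. Integrate $\sigma^{m-1}(1+Z^2)|\nabla F|^2$ by parts. Then use Cauchy--Schwarz, \eqref{Fd}, and \eqref{Z} with $W=\sigma^{m-1}\ell^2$:
\[
\I{\tau|\nabla F|^2}\lesssim\I{\ell\sd|\Delta F|+\ell^2\sd^2+\sigma^{-1}\ell^2|\nabla Z|^2}\lesssim\I{\ell^2\sd(|H|+\sd)} .
\]
Inserting this in \eqref{s1} and absorbing $|H|^2$, we obtain
\begin{equation}\label{s2}
\mathcal I\lesssim\I{\ell^4\sd^2}+1 .
\end{equation}

\smallskip
\emph{Step 3: the region $T\ge16n$.} By Theorem \ref{C0}, for a suitable $C$ the function $h=u+C\sigma^{1-\kappa}$ is positive and comparable to $\sigma^{1-\kappa}$. It satisfies $\Delta h\le n-T+C\sigma^{-\kappa}T$. Thus $-\Delta h\ge T/2$ on $\{Z>0\}$, outside a fixed compact set. Apply Hardy's inequality
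\[
\int\frac{-\Delta h}{h}f^2\mu\le\int|\nabla f|^2\mu
\]
to $f=\sigma^{(m-1)/2}Z$. By \eqref{Z} we get $\I{\sigma^{\kappa-2}TZ^2}\lesssim\I{\sd(|H|+\sd)}+1$. Where $T\ge16n$ we have $\sigma^2\sd^2\lesssim TZ^2$. Hence
\begin{equation}\label{s3}
\I{\sigma^\kappa\sd^2\,1_{\{T\ge16n\}}}\lesssim\I{\sd^2}+\mathcal I+1 .
\end{equation}

\smallskip
\emph{Step 4: the region $T\le16n$.} If $\lambda_i$ are the eigenvalues of $\omega_0$ with respect to $\omega$, then
\[
w:=T-n+F=\sum(\lambda_i-1-\log\lambda_i)\ge0,
\]
and $\sigma^2\sd^2\lesssim w$ where $T\le16n$. Let $k=(1+x)^m$ and $j=(1+x_0)/(1+x)$. By Theorem \ref{C0}, $k$ is comparable to $\sigma^m$, $j$ is bounded, and $|j-1|\lesssim|\xi u|/\sigma$. We integrate $\dv(k\nabla u)$, and we also integrate \eqref{DH} along the path $\Phi_*+su$. This gives the two identities
\[
\int k\big(T-n+m(j-1)\big)\mu=0,\qquad\int k\big(j^me^{-F}-1\big)\mu=0 .
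\]
Combining them, the first order terms cancel:
\[
\int kw\,\mu=\int k\Big(B+(j^m-1)(e^{-F}-1)+\big(j^m-1-m(j-1)\big)\Big)\mu .
\]
The bracket is $\lesssim B+(j-1)^2e^{-F}$, as one sees by treating $|F|\le1$ and $|F|>1$ separately. Therefore
\[
\I w\lesssim\I B+\int\sigma^{m-2}(\xi u)^2\mu_0 .
\]
To estimate the last term we use $\xi u=u-2Q$. Integration by parts along $\xi$ gives
\[
2\int\sigma^{m-2}uQ\,\mu_0=\int\sigma^{m-2}u^2\Big(1+\frac{m-2}2\,\frac{\xi\sigma}\sigma+\frac12\dv_0\xi\Big)\mu_0 .
\]
Also $\sigma^{-2}Q^2\mu_0\lesssim(Q^2+B)\mu$. Indeed $\mu_0\lesssim\mu$ where $F\ge-1$, while $\mu_0\lesssim B\mu$ where $F<-1$. So
\begin{equation}\label{uu}
\int\sigma^{m-2}\big(u^2+(\xi u)^2\big)\mu_0\lesssim\int\sigma^{m-2}Q^2\mu_0+1\lesssim\mathcal I+1,
\end{equation}
and we conclude that
\begin{equation}\label{s4}
\I{\sigma^2\sd^2\,1_{\{T\le16n\}}}\lesssim\mathcal I+1 .
\end{equation}

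By \eqref{s2}, \eqref{s3} and \eqref{s4}, $\I{\sigma^\kappa\sd^2}\lesssim\I{\ell^4\sd^2}+1$. Both sides are finite, and $\ell^4\sigma^{-\kappa}\to0$ at infinity. So $\I{\sigma^\kappa\sd^2}\lesssim1$. The proposition follows from \eqref{s2} and \eqref{uu}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{high}]
We first show that $|u|\le C_m\sigma^{-m}$ for all $m$. The upper bound follows from $\Delta_0u\ge-n$, Proposition \ref{decay} and the mean value inequality on small balls. For the lower bound at a point with $\rho=L$ large, rescale by $L$, so that the point becomes $z_0\in\{\rho=1\}$. On a small fixed ball about $z_0$, take
\[
\psi=\Phi_*^L-c|z-z_0|^2-L^{-m}.
\]
Since $|u^L|\le CL^{-\kappa}$, the set $\{\Phi^L<\psi\}$ is relatively compact in the ball. It lies in $\{u^L<-L^{-m}\}$, so by Proposition \ref{decay} its measure is $O(L^{-N})$ for every $N$. Lemma \ref{comp}(1) and \eqref{two} give $u^L(z_0)\ge-C_mL^{-m}$.

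By convexity, $\xi\xi u\ge-C\sigma$. So $\xi u$ also decays faster than any power of $\sigma$, and $R=P_0+Q$ is uniformly bounded.

Cover $\bC^n$ by holomorphic charts of uniform size, in which $\omega_0$ is uniformly Euclidean and has a potential bounded in every $C^k$. Proposition \ref{decay} shows that, in such a chart, $|F|\le1$ and $|dd^cu|_0\le\sigma^{-m}$ outside a set of measure $O(\sigma^{-m})$, for every $m$. Since $|F|\le C\log\sigma$, the function $e^{|F|}$ is uniformly bounded in each $L^p$ of the chart. Apply Lemma \ref{Lp} with $\theta$ a small multiple of a smoothed distance to the centre of the chart. We obtain uniform $L^p$ bounds for $S$ and $T$.

By H\"older's inequality, $dd^cu$ is then $O(\sigma^{-m})$ in $L^p$ for all $p$ and $m$. Hence $u$ is $O(\sigma^{-m})$ in $W^{2,p}$, and $R$ is uniformly bounded in $W^{1,p}$. Lemma \ref{local} gives $C^{-1}\omega_0\le\omega\le C\omega_0$ and a uniform $C^{2,\beta}$ bound for $u$.

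Finally, a uniform $C^{k,\beta}$ bound for $u$ gives, by interpolation, decay faster than any power in $C^{k,\beta/2}$. This bounds $R$ in $C^{k-1,\beta/2}$, and hence $u$ in $C^{k+3,\beta/2}$. The theorem follows by induction.
\end{proof}

\section{When the initial metric is a cone}

In this section we prove the existence part of Theorem \ref{main1}, by deforming the cone.

Let $\rho$ be a positive invariant function with $\xi\rho=\rho$. The vector field $\sum a_jz_j\partial_{z_j}$ lies in the kernel of $dd^c\log\rho$. The function $\rho$ is a cone potential exactly when $dd^c\log\rho$ is positive on the quotient, that is, when $\{\rho=1\}$ is strictly pseudoconvex. In particular, the function $\rho_a$ defined by $\sum|z_j|^2\rho_a^{-a_j}=1$ is a cone potential.

We join $|z|^2$ to a given $\rho$ by a path $\rho_{(s)}$, $0\le s\le2$, in two legs. On the first leg we move the weights of $\rho_a$ linearly from $(1,\dots,1)$ to $a$. On the second we take $\rho_{(s)}=\rho_a^{2-s}\rho^{s-1}$. On the first leg all functions will be invariant under the full diagonal torus, and on the second under the Reeb flow.

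For $s=0$, $|z|^2$ is itself an expander. On each leg, the set of $s$ for which there is an expander with the stated invariance is closed, by Theorem \ref{high}. It remains to prove the following.

\begin{prop}\label{open}
On each leg this set is open.
\end{prop}

\begin{proof}
Let $\Phi_{*,s}+u$ be an expander for the parameter $s$. For $s'$ near $s$, put
\[
\Psi=\Phi_{*,s'}+\big(1-\chi(\rho_{(s)}/r)\big)u,\qquad\mathcal N(\Psi)=R(\Psi)-\tfrac12(\Psi-\xi\Psi).
\]
From now on $\xi$, $\rho$, $\sigma$ and $\omega_0$ belong to $s'$. Fix $k>n+2$. If we take first $r$ large and then $s'$ close to $s$, the norm $\|\mathcal N(\Psi)\|_{W^{k,2}}$ is as small as we wish. At the same time $dd^c\Psi$ stays uniformly equivalent to $\omega_0$, with uniform bounds on any fixed number of derivatives.

The linearization of $-\mathcal N$ at $\Psi$ is
\[
\mathcal Lv=\Delta^2v+\langle\Ric,dd^cv\rangle+\tfrac12(v-\xi v).
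\]
We have $2\Delta R+\dv\xi=n+2\Delta\mathcal N(\Psi)$. By \eqref{lich}, for compactly supported $v$,
\begin{equation}\label{coer}
\int v\mathcal Lv\,\mu=\int\Big(|Dv|^2+\Big(\frac{n+2}4+\frac12\Delta\mathcal N(\Psi)\Big)v^2\Big)\mu\ge c\|v\|_{W^{2,2}}^2 .
\end{equation}
The last step uses Bochner's formula and the curvature bound.

Given $f\in W^{k,2}$, solve $\mathcal Lv=f$ in $W_0^{2,2}$ of large balls by the Lax--Milgram theorem, and pass to a limit $v\in W^{2,2}$. The field $\xi$ is unbounded, but $\dv\xi$ is bounded, the commutator $[\nabla^l,\nabla_\xi]$ has order $l$ and bounded coefficients, and the cutoffs $\zeta=1-\chi(\rho/\Lambda)$ satisfy $|\xi\zeta|\le C$. So we may apply $\nabla^l$ to the equation, pair with $\zeta^4\nabla^lv$, and use G\aa rding's inequality. By induction on $l\le k+2$,
\[
\|v\|_{W^{k+4,2}}\le C\|f\|_{W^{k,2}} .
\]
The same cutoffs extend \eqref{coer} to such solutions. Thus $v$ is unique, and it is invariant if $f$ is.

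The term containing $\xi$ is linear. Hence $\mathcal N(\Psi+v)=\mathcal N(\Psi)-\mathcal Lv+q(v)$, where $q:W^{k+4,2}\to W^{k,2}$ is smooth near $0$ and vanishes to second order. The contraction principle gives a small invariant $v$ with $\mathcal N(\Psi+v)=0$. The equation is quasilinear, so differentiating it and repeating the energy estimate gives $v\in W^{l,2}$ for all $l$.

It remains to check the decay of $u'=\Psi+v-\Phi_{*,s'}$. By \eqref{ueq},
\[
\Delta_0^2u'+\tfrac12(u'-\xi u')=E+\mathcal Pu',
\]
where $\mathcal P$ is a linear operator of order four whose coefficients tend to zero at infinity with all derivatives. Let $W=(\sigma/(1+\eps\sigma))^m$. This weight is bounded and satisfies $\xi W\ge0$. For $l\ge1$, $|\nabla_0^lW|/W\to0$ at infinity, uniformly in $\eps$. Pairing the equation with $W^2u'$ gives
\[
\|Wu'\|_{W^{2,2}}\le C\|WE\|_{L^2}+C\|Wu'\|_{W^{2,2}(K)},
\]
where $C$ and the compact set $K$ are independent of $\eps$. Hence $\sigma^mu'\in L^2$ for all $m$, and by interpolation $u'$ decays rapidly.
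\end{proof}

This proves existence in Theorem \ref{main1}, with the stated asymptotics. Uniqueness is proved at the end of the next section.

\section{When $M$ is compact}

We now prove Theorem \ref{main2}. For ease of notation let $\Sigma=\{p\}$; the construction is the same at each point. Adding $\underline Rt$ to the potential, we solve $\partial_t\varphi=R(\omega_\varphi)$. Let $\Phi$ be any expander asymptotic to $\rho=\rho_p$. We will not use its invariance. Extend $\rho$ from a neighbourhood of $p$ to a smooth positive function on $M\setminus\{p\}$, fix an integer $N\ge1$, and set
\[
\mathsf w=\sqrt t\,\Big(\frac{\sqrt t}{\rho+\sqrt t}\Big)^{2N}.
\]

\subsection*{The approximate solution}
On $M\setminus\{p\}$ the flow has a formal Taylor series $\varphi_0+\sum t^k\varphi_k$. The series for the cone is $\rho+\sum t^k\rho_k$. By scaling, $|\nabla^l(\varphi_k-\rho_k)|=o(\rho^{1-2k-l/2})$ at $p$. Near $p$ put
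\[
\mathcal T=h+\varphi_0+\sum_{k=1}^Nt^k\varphi_k,\qquad\mathcal T_c=\rho+\sum_{k=1}^Nt^k\rho_k,
\]
and define $\hat\varphi$ by
\[
h+\hat\varphi=\Phi_t+\chi(\rho/\sqrt t)(\mathcal T-\mathcal T_c).
\]
For $\rho\ge2\sqrt t$ the right side is $\mathcal T+(\Phi_t-\mathcal T_c)$. By Lemma \ref{qual}, $\Phi_t-\mathcal T_c=O(t^{N+1}\rho^{-1-2N})$, with the corresponding bounds for derivatives. We cut this term off on a fixed annulus, and take $\hat\varphi=\varphi_0+\sum_{k=1}^Nt^k\varphi_k$ outside.

For small $t$, $\hat\omega=\omega_{\hat\varphi}$ is a K\"ahler metric, and $t^{-1/2}\hat\omega$ has uniformly bounded geometry. Fix $0<\beta<1$. On each cylinder $B_{\hat\omega(t)}(z,t^{1/4})\times[t/2,t]$ we use parabolic H\"older norms, after rescaling the cylinder to unit size. Let $\|v\|_X$ be the supremum, over all these cylinders with $t\le t_0$, of the $C^{4+\beta,1+\beta/4}$ norm of $v$ divided by $\mathsf w(z,t)$. Define $\|f\|_Y$ in the same way, using the $C^{\beta,\beta/4}$ norm divided by $\mathsf w(z,t)/t$.

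The error $e=R(\hat\omega)-\partial_t\hat\varphi$ satisfies
\begin{equation}\label{err}
\|e\|_Y\to0\quad\text{as }t_0\to0 .
\end{equation}
To see this, let $K$ be large. On $\{\rho\ge K\sqrt t\}$, Taylor's formula gives
\[
|e|\le Ct^N\rho^{-1-2N}\le CK^{-1}\mathsf w/t,
\]
and likewise for the rescaled derivatives. On $\{\rho\le2K\sqrt t\}$, the rescalings of $h+\hat\varphi$ converge smoothly to the exact solution generated by $\Phi$.

\begin{lem}\label{lin}
For small $t_0$, the operator
\[
\mathcal Av=\partial_tv+\Delta^2v+\langle\Ric,dd^cv\rangle
\]
of the metrics $\hat\omega$ is an isomorphism $X\to Y$. Its inverse is bounded independently of $t_0$.
\end{lem}

\begin{proof}
It suffices to show $\|v\|_X\le C\|\mathcal Av\|_Y$. Surjectivity then follows by solving with right sides $\chi(t/\eps)f$ and zero initial data, and letting $\eps\to0$. By interior Schauder estimates we only need to bound $\sup|v|/\mathsf w$.

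Suppose that the bound fails along a sequence $t_0\to0$. Then there are $v_i$ with $\sup|v_i|/\mathsf w=1$ and $\|\mathcal Av_i\|_Y\to0$, and points $(z_i,t_i)$ with $t_i\to0$ at which $|v_i|\ge\mathsf w/2$. Divide time by $t_i$, the metric by $\sqrt{t_i}$, and $v_i$ by $\mathsf w(z_i,t_i)$. Along a subsequence, the metrics converge to $dd^c\Phi_t$ on $\bC^n$ if $\rho(z_i)/\sqrt{t_i}$ stays bounded, and to the static flat metric on $\bC^n$ if it tends to infinity. In either case we obtain a nonzero solution of $\mathcal Av=0$ on $\bC^n\times(0,1]$, along an exact Calabi flow, with $|v|\le C\sqrt t$.

In the flat case put $\rho=|z|^2$. Let $W>0$ be smooth, equal to $1$ on $\{\rho\le1\}$ and to $e^{-\sqrt\rho}$ near infinity. By \eqref{lich} and $\partial_t\mu_t=\Delta R\,\mu_t$,
\begin{align*}
\frac d{dt}\int W^2v^2\mu_t&=-2\operatorname{Re}\int\langle Dv,D(W^2v)\rangle\mu_t-\int v^2\langle\nabla R,\nabla W^2\rangle\mu_t\\
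&\le-\int W^2|Dv|^2\mu_t+C\int_{\{\rho\ge1\}}W^2(|\nabla v|^2+v^2)\mu_t\\
&\le C\int W^2v^2\mu_t .
\end{align*}
The error terms are supported in $\{\rho\ge1\}$, and the geometry of $\{\rho\ge\frac12\}$ is bounded uniformly for $0<t\le1$. The last line uses the interior estimate for $D$, whose symbol is injective, and interpolation. Since $\int W^2v^2\mu_t\to0$ as $t\to0$, Gronwall's lemma gives $v=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The function $\varphi=\hat\varphi+v$ solves the flow if $\mathcal Av=e+q(v)$, where $q$ is the nonlinear remainder of the scalar curvature. Since $\mathsf w\le\sqrt t$, on a small ball of $X$ we have $\omega_\varphi>0$ and
\[
\|q(v)-q(v')\|_Y\le C\big(\|v\|_X+\|v'\|_X\big)\|v-v'\|_X .
\]
By \eqref{err} and Lemma \ref{lin}, for small $t_0$ the contraction principle gives a solution $v$. Its norm on $(0,t]$ tends to $0$ as $t\to0$. Interior regularity on the rescaled cylinders shows that $v$ is smooth, and that all its rescaled derivatives are $O(\mathsf w)$. This proves (1) and (3).

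Let $\tilde\varphi$ be the weak flow from $\varphi_0$. By Theorem \ref{known}(3), for $0<s<t$,
\[
d_2\big(\varphi(t),\tilde\varphi(t)\big)\le d_2\big(\varphi(s),\tilde\varphi(s)\big).
\]
The right side tends to $0$ as $s\to0$. The same argument applies to any smooth flow tending to $\varphi_0$ in $d_2$, which proves (4).

In particular $\varphi$ does not depend on $N$. On compact subsets of $M\setminus\{p\}$ we have $\mathsf w=O(t^{N+1/2})$. As $N$ is arbitrary, (2) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{through}]
The weak flow is $d_2$-continuous, so its value at $t_*$ is the given conical potential. By the semigroup property and Theorem \ref{main2}, it is smooth on $M\times(t_*,t_*+t_0]$. Away from $\Sigma$ it is smooth up to $t=t_*$ from both sides. The one-sided time derivatives agree, because the equation determines them.
\end{proof}

\begin{proof}[Proof of uniqueness in Theorem \ref{main1}]
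Every cone potential occurs on a compact manifold. To see this, take a coordinate ball in any $M$ with $\omega_M=dd^ch$, and a cutoff $\zeta$ supported in the ball and equal to $1$ near $0$. For $\eps$ small and $C$ large, the regularized maximum of $h+\eps\zeta\log|z|^2$ and $\rho-C$ is strictly psh away from $0$. It equals $h$ near the boundary and $\rho-C$ near $0$. So it defines a potential $\varphi_0$ with a conical singularity modelled on $\rho$.

The proof of Theorem \ref{main2} applies to every expander $\Phi$ asymptotic to $\rho$. By (3) and (4), it identifies $\Phi$ with the rescaled limit at $p$ of the weak Calabi flow from $\varphi_0$. Hence there is only one such $\Phi$.
\end{proof}

\end{document}
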